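\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\title[Orbits of lattices on frames at the optimal scale]{Uniform distribution of orbits of lattices on spaces of frames at the optimal scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{col}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\V}{\mathcal{V}_{n,l}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\End}{\operatorname{End}}
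\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
Let a lattice $\Gamma\subset\SL(n,\R)$ act on the space of $l$-frames in $\R^n$. Gorodnik found the asymptotic number of $\gamma\in\Gamma$ of norm less than $T$ that carry a frame $v$ with dense orbit into a fixed set. We prove that, for almost every pair $(v,w)$, his formula holds with a power saving for sets that shrink to $w$ at any rate $T^{-\kappa}$ with $\kappa<(n-1)(n-l)/(nl)$. This range is optimal. The result covers all lattices when $n=2$, and the lattices commensurable with $\SL(n,\Z)$ when $n\ge3$. It determines the generic exponent of approximation by these orbits. For every lattice acting on the plane, this exponent is $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SL(n,\R)$ and $1\le l\le n-1$. We regard an $l$-frame in $\R^n$ as an $n\times l$ matrix of rank $l$. The group $G$ acts transitively on the space $\V$ of such frames. Write $\Vol(v)$ for the $l$-dimensional volume of a frame, $\vol$ for Lebesgue measure, and $\|\cdot\|$ for the Euclidean norm of vectors and matrices. For a lattice $\Gamma\subset G$, put
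$$
N_T(\Omega,v)=\#\{\gamma\in\Gamma:\|\gamma\|<T,\ \gamma v\in\Omega\},
$$
and set
$$
M=(n-1)(n-l),\qquad \kappa_0=\frac{(n-1)(n-l)}{nl}.
$$
Our starting point is the following result.

\begin{thm}[Gorodnik \cite{G}]\label{th_G}
There is $c_\Gamma=c_{\Gamma,l}>0$ such that, if $\Gamma v$ is dense in $\V$ and $\Omega\subset\V$ is a relatively compact Borel set with null boundary, then as $T\to\infty$,
\begin{equation}\label{eq_G}
N_T(\Omega,v)\sim\cM_T(\Omega,v):=c_\Gamma\Vol(v)^{1-n}\,T^{M}\int_\Omega\frac{du}{\Vol(u)}.
\end{equation}
\end{thm}

The case $n=2$ is due to Ledrappier \cite{L} and Nogueira \cite{N}, and general norms were treated by Gorodnik and Weiss \cite{GW}. Error terms were obtained by Maucourant and Weiss \cite{MW} for $n=2$, and by Gorodnik and Nevo \cite{GN} for almost every starting point in a general setting.

We ask how small $\Omega$ can be. If $\Omega$ is a ball of radius $T^{-\kappa}$, the main term has order $T^{M-\kappa nl}$, which tends to infinity exactly when $\kappa<\kappa_0$. Even the existence of one orbit point in such a ball has been known only in a shorter range. Following Laurent and Nogueira \cite{LN1}, let $\mu(v,w)$ be the supremum of those $\kappa$ for which $\|\gamma v-w\|<\|\gamma\|^{-\kappa}$ for infinitely many $\gamma\in\Gamma$. Let $\hat\mu(v,w)$ be the supremum of those $\kappa$ for which the system $\|\gamma\|<T$, $\|\gamma v-w\|<T^{-\kappa}$ is solvable for all large $T$.

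\begin{thm}[Laurent, Nogueira \cite{LN1,LN2}; Kelmer \cite{K}]\label{th_K}
Let $n=2$, and suppose that the nonzero spectrum of the Laplacian on $\Gamma\backslash\mathbb{H}$ lies in $[\frac14-\tau^2,\infty)$, where $\tau\ge0$. Then for almost every $(v,w)$,
$$
\frac{1-2\tau}{3}\le\hat\mu(v,w)\le\mu(v,w)\le\frac12.
$$
\end{thm}

Laurent and Nogueira asked for the generic value of these exponents, and Kelmer suggested that it may be $1/2$ regardless of $\tau$. For $n\ge3$ and $l=1$, Ghosh, Gorodnik and Nevo \cite{GGN1} placed the generic uniform exponent between $(n-1)/n$ and $\kappa_0=(n-1)^2/n$. In \cite{GGN2} they record its exact value as an open problem for every lattice and in every dimension.\footnote{They work with $\|\gamma^{-1}v-w\|$ and point out that their method also applies to $\|\gamma v-w\|$. For $n\ge3$ these are different problems. We treat the second, which is the one in Theorem \ref{th_G}.}

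We show that the full asymptotic formula holds throughout the range $\kappa<\kappa_0$. Denote by $\partial_\rho\Omega$ the $\rho$-neighborhood of the boundary of $\Omega$.

\begin{thm}\label{th_main}
Let $\Gamma$ be any lattice in $\SL(2,\R)$, or a lattice in $\SL(n,\R)$, $n\ge3$, commensurable with $\SL(n,\Z)$. For every $\kappa\in(0,\kappa_0)$ there is $\delta>0$ such that for almost every $(v,w)\in\V\times\V$ there are $r_0,C>0$ with the following property. If $T\ge2$, $T^{-\kappa}\le r\le r_0$, and $\Omega$ is a Borel subset of the ball of radius $r$ about $w$, then
$$
\big|N_T(\Omega,v)-\cM_T(\Omega,v)\big|\le C\,T^M\Big(r^{nl}T^{-\delta}+\vol(\partial_{rT^{-\delta}}\Omega)\Big).
$$
\end{thm}

\begin{col}\label{c_exp}
Let $\Gamma$ be as in Theorem \ref{th_main}. For almost every $(v,w)$, formula \eqref{eq_G} holds with $\Omega$ the ball of radius $T^{-\kappa}$ about $w$, for every $\kappa\in(0,\kappa_0)$, and
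$$
\hat\mu(v,w)=\mu(v,w)=\frac{(n-1)(n-l)}{nl}.
$$
\end{col}

\begin{example}
For almost all $v,w\in\R^2$ and every $0<\kappa<1/2$,
$$
\#\{\gamma\in\SL(2,\Z):\|\gamma\|<T,\ \|\gamma v-w\|<T^{-\kappa}\}\sim\frac{12}{\pi}\,\frac{T^{1-2\kappa}}{\|v\|\,\|w\|}.
$$
For $\SL(3,\Z)$ acting on $\R^3$ the generic exponent is $4/3$, where the method of \cite{GGN1} gives the lower bound $2/3$.
\end{example}

\begin{remark}
Unlike Theorem \ref{th_G}, our result concerns almost every pair. Some condition on $v$ beyond density of its orbit is needed, since the exponents depend on its Diophantine type \cite{LN1}. For $n\ge3$ we expect Theorem \ref{th_main} to hold for all lattices, but we do not prove this. The assumption on $\Gamma$ is used only to obtain the bound \eqref{eq_L2} below.
\end{remark}

In Section \ref{s_ker} we introduce the discrepancy of a function on $G$ and state a mixing theorem for long thin boxes (Theorem \ref{th_mix}). Section \ref{s_ud} derives Theorem \ref{th_main} from it, using the duality principle as in \cite{L,G,GW,GN}. The main new ingredient is in Section \ref{s_count}: an essentially sharp bound for the mean number of endomorphisms of a random lattice that map the unit ball into a thin ellipsoid. The mixing theorem is proved in Section \ref{s_mix}, from this bound when $n\ge3$ and from the prime geodesic theorem when $n=2$. The Appendix contains a volume computation and a count of ideals.

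The use of a counting bound as a substitute for temperedness goes back to Sarnak and Xue \cite{SX}. Golubev and Kamber \cite{GK} combine such bounds with a spectral gap, as we do. Density estimates have led to optimal exponents for other actions \cite{JK,FGN}, and our counting bound is an archimedean relative of the density theorem of Assing and Blomer \cite{AB}, although its proof uses no automorphic forms. Adjoining a cyclic vector to a matrix is the unfolding of Jacquet and Zagier \cite{JZ}, and the link between orbital integrals and ideals of $\Z[t]/(f)$ appears in Yun \cite{Y}. See \cite{BGS} for a different approach to integer matrices with given characteristic polynomial.

\section{Kernels and boxes}\label{s_ker}

Let $dg$ be the Haar measure on $G$ that gives $\X=\Gamma\backslash G$ measure one. We write $|\cdot|$ for the measure of subsets of $G$ and of $\X$. For $F\in L^1(G)$ define
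$$
K_F(x,y)=\sum_{\gamma\in\Gamma}F(x^{-1}\gamma y),\qquad
D(F)=\int_\X\int_\X\Big|K_F(x,y)-\int_GF\Big|\,dx\,dy.
$$
The integral of $K_F$ in either variable is $\int_GF$. The \emph{discrepancy} $D$ is a seminorm, it satisfies $D(F)\le2\|F\|_1$, and it does not change when $F$ is translated on the left or on the right.

Let $e_1,\dots,e_n$ be the standard basis and $e^0=(e_1,\dots,e_l)$. Put
$$
P=\{k\in G:ke_n\in\R e_n\},\qquad u(y)=1+y\,{}^te_n\quad(y\in\R^{n-1}\subset\R^n).
$$
Let $g^\flat$ be the upper left $(n-1)\times(n-1)$ block of $g$. If $\det g^\flat\ne0$, then $g=ku(y)$ for unique $k\in P$ and $y$. The first $n-1$ columns of $k$ are those of $g$, and $ke_n=e_n/\det g^\flat$. In these coordinates $dg=dk\,dy$, where $dk$ is a left Haar measure on $P$.

For $0<r\le1$, put $\eta_i=r$ if $i\le l$ and $\eta_i=1$ if $l<i<n$. For $Z\ge2$ and small $\beta>0$, define the box
$$
S_\beta=\{ku(y):\ k\in P,\ \|ke_i-e_i\|\le\beta\eta_i\ (i<n),\ \|y\|\le\beta Z\}.
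$$
Here $k=1+O(\beta)$, and
\begin{equation}\label{eq_volS}
|S_\beta|\asymp\beta^{n^2-1}r^{nl}Z^{n-1}.
\end{equation}
The next theorem says that a box carries a measure of small discrepancy as soon as its volume is large.

\begin{thm}\label{th_mix}
Let $\Gamma$ be as in Theorem \ref{th_main} and $0<\sigma\le1$. There are $b,c>0$ such that, whenever $Z$ is large and $r^{nl}Z^{n-1}\ge Z^\sigma$, there is a probability density $F$ supported in $S_\beta$, $\beta=Z^{-b}$, with $D(F)\ll Z^{-c}$.
\end{thm}

It is proved in Section \ref{s_mix}, by means of the following lemma. For a large constant $C_0=C_0(n)$, let
$$
S'_\beta=\{s\in G:\|(s-1)e_i\|\le C_0\beta\eta_i\ (i<n),\ \|(s-1)e_n\|\le C_0\beta Z\}.
$$

\begin{lem}\label{l_second}
Let $\beta Z\ge1$, let $F$ be the uniform probability density on $S_\beta$, and put $\Phi(s)=\int_GF(g)F(sg)\,dg$. For every Borel set $C\subseteq\X$,
$$
\int_C\int_\X K_F(x,y)^2\,dy\,dx=\int_C\sum_{\gamma\in\Gamma}\Phi(x^{-1}\gamma x)\,dx.
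$$
If $\Sigma\subseteq\Gamma$ is a union of conjugacy classes, then
$$
\int_C\sum_{\gamma\in\Sigma}\Phi(x^{-1}\gamma x)\,dx\le\frac1{|S_\beta|}\sup_k\int_{Ck}\#\{\gamma\in\Sigma:x^{-1}\gamma x\in S'_\beta\}\,dx,
$$
where $k$ runs over a fixed compact subset of $G$.
\end{lem}

\begin{proof}
The identity follows by unfolding the integral in $y$. If $g=ku(y)$ and $sg=k'u(y')$ both lie in $S_\beta$, then $k^{-1}sk=k^{-1}k'u(y'-y)\in S'_\beta$. To get the inequality, fix $g$ in the definition of $\Phi$ and substitute $xk$ for $x$.
\end{proof}

\section{Uniform distribution in small sets}\label{s_ud}

\subsection{Volume estimates}

The following lemma is proved in the Appendix.

\begin{lem}\label{l_vol}
Uniformly for $v$ and Borel sets $\Omega$ in a compact subset of $\V$,
$$
|\{g\in G:\|g\|<T,\ gv\in\Omega\}|=\big(1+O(T^{-1/2})\big)\cM_T(\Omega,v).
$$
\end{lem}

Fix a compact set $\cD\subset G$. In this section implied constants may depend on $\cD$, but exponents do not. We assume that $r\le r_1$, where $r_1=r_1(\cD)$ is small. A \emph{cube} is a cube in $[-2,2]^{nl}$ with edges parallel to the axes. For a cube $Q$ and $h_1,h_2\in\cD$, define the tube
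$$
B(h_1,h_2,Q,r,T)=\{g\in G:\ h_1(ge^0-e^0)\in rQ,\ \|h_1gh_2^{-1}\|<T\}.
$$
If $B$ is this tube, $w=h_1e^0$ and $v=h_2e^0$, then
\begin{equation}\label{eq_dual}
\begin{split}
K_{1_B}(\Gamma h_1,\Gamma h_2)&=N_T(w+rQ,v),\\
|B|&=\big(1+O(T^{-1/2})\big)\cM_T(w+rQ,v).
\end{split}
\end{equation}

\subsection{Discrepancy of tubes}

\begin{pro}\label{p_tube}
For every $\kappa<\kappa_0$ there is $\delta_1>0$ such that, for large $T$ and $T^{-\kappa}\le r\le r_1$, every tube $B=B(h_1,h_2,Q,r,T)$ satisfies $D(1_B)\ll r^{nl}T^{M-\delta_1}$.
\end{pro}

\begin{proof}
Put $Z=T^{n-l}$, so that $r^{nl}Z^{n-1}=r^{nl}T^M\ge Z^\sigma$ for some $\sigma=\sigma(\kappa)\in(0,1]$. Take $\beta$ and $F$ from Theorem \ref{th_mix}. Let
$$
a=\diag(\underbrace{1,\dots,1}_{l},\underbrace{T,\dots,T}_{n-l-1},T^{-(n-l-1)}),\qquad E=Ba^{-1}.
$$
Then $D(1_B)=D(1_E)$. For $g\in E$ we have $ge^0=e^0+O(r)$, the next $n-l-1$ columns of $g$ are bounded, and the last one is $O(Z)$.

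Let $B^-\subseteq B$ be the tube obtained by shortening the edges of $Q$ by $C_1\beta^{1/2}$, keeping its center, and replacing $T$ by $(1-C_1\beta^{1/2})T$. Put
$$
E^-=\{g\in B^-a^{-1}:|\det g^\flat|\ge\beta^{1/4}\}.
$$
If $g=ku(y)\in E^-$, then $\|k\|\ll\beta^{-1/4}$ and $\|y\|\ll\beta^{-1/4}Z$. So for $g'\in kS_\beta u(y)$,
$$
\|(g'-g)e_i\|\ll\beta^{1/2}\eta_i\quad(i<n),\qquad\|(g'-g)e_n\|\ll\beta^{1/2}Z.
$$
Hence $kS_\beta u(y)\subseteq E$ if $C_1$ is large enough.

We claim that
\begin{equation}\label{eq_Eminus}
|E\setminus E^-|\ll(\beta^{1/24}+T^{-1/2})\,r^{nl}T^M.
\end{equation}
The required bound for $|B\setminus B^-|$ follows from \eqref{eq_dual}. It remains to treat the $g\in E$ with $|\det g^\flat|<\beta^{1/4}$, which exist only if $l<n-1$. Fix the first $l$ columns, which range over a set of measure $O(r^{nl})$. Subtract combinations of them from the next $n-l-1$ columns so as to clear the top $l$ rows, and let $Y$ be the remaining $(n-l)\times(n-l-1)$ matrix. It is bounded, and $|\det g^\flat|\asymp|\det Y_0|$, where $Y_0$ is $Y$ without its last row. For given $Y$, the last column contributes $O(Z^{n-1}/\Vol(Y))$ to the Haar measure. The function $\Vol(Y)^{-3/2}$ is locally integrable, and the set where $|\det Y_0|<t$ has measure $O(t^{1/2})$. H\"older's inequality now gives \eqref{eq_Eminus}.

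Consider the following average of translates of $F$:
$$
F'(g')=\int_{ku(y)\in E^-}F\big(k^{-1}g'u(y)^{-1}\big)\,dk\,dy.
$$
It vanishes outside $E$, its integral is $|E^-|$, and $D(F')\le|E^-|D(F)$. The modular function of $P$ is $1+O(\beta)$ on the $P$-components of $S_\beta$. So, extending the integral to all $k$ and $y$, we get $F'\le1+O(\beta)$. Therefore $\|1_E-F'\|_1\ll|E\setminus E^-|+\beta|E|$, and
$$
D(1_E)\ll\big(D(F)+\beta^{1/24}+T^{-1/2}\big)r^{nl}T^M.\qedhere
$$
\end{proof}

\subsection{Uniform distribution}

\begin{proof}[Proof of Theorem \ref{th_main}]
It is enough to consider $w=g_1e^0$ and $v=g_2e^0$ for almost every $(g_1,g_2)\in\cD\times\cD$, and large $T$. We may assume that $r$ is a power of $2$. Take $\delta_1$ from Proposition \ref{p_tube} for an exponent between $\kappa$ and $\kappa_0$. Let $0<\alpha\le1/2$ be small, and for large $j$ put $\theta=2^{-\alpha j}$.

Divide $\R^{nl}$ into a grid with edges $\theta$. For each grid cube $Q$ that meets the unit ball, let $Q^\pm$ be the concentric cubes with edges $\theta(1\pm C_2\theta)$. Let $\mathcal{B}_j$ be the family of tubes $B(h_1,h_2,Q^\pm,r,T')$ in which $h_1,h_2$ lie in a $\theta^2$-net of $\cD$, the number $T'\in[2^{j-1},2^{j+2}]$ is a power of $1+\theta$, and $r\in[2^{-(j+1)\kappa},r_1]$ is a power of $2$. Then $\#\mathcal{B}_j\ll j\theta^{-A}$ for some $A=A(n)$. By Proposition \ref{p_tube} and Markov's inequality, for each $B\in\mathcal{B}_j$ we have
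\begin{equation}\label{eq_good}
\big|K_{1_B}(x,y)-|B|\big|\le\theta^{nl+1}r^{nl}2^{jM}
\end{equation}
outside a set of measure $O(2^{-j\delta_1}\theta^{-nl-1})$. Choose $\alpha<\delta_1/(A+nl+1)$. By the Borel--Cantelli lemma, for almost every $(g_1,g_2)$, inequality \eqref{eq_good} holds at $(\Gamma g_1,\Gamma g_2)$ for all large $j$ and all $B\in\mathcal{B}_j$.

Fix such a pair and let $2^j\le T<2^{j+1}$. If $C_2$ is large, then for each grid cube $Q$ there are $B^\pm\in\mathcal{B}_j$, with $h_i=g_i+O(\theta^2)$ and $T'=T(1+O(\theta))$, such that
$$
B^-\subseteq B(g_1,g_2,Q,r,T)\subseteq B^+.
$$
From \eqref{eq_dual} and \eqref{eq_good} we obtain
$$
N_T(w+rQ,v)=\cM_T(w+rQ,v)+O(\theta^{nl+1}r^{nl}T^M).
$$
Sum this over the cubes $w+rQ$ contained in $\Omega$, and over those that meet $\Omega$. There are $O(\theta^{-nl})$ of them, and the cubes in the second family but not in the first lie within $O(\theta r)$ of $\partial\Omega$. The theorem follows with $\delta=\alpha/2$.
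\end{proof}

\begin{proof}[Proof of Corollary \ref{c_exp}]
Theorem \ref{th_main}, applied to a sequence of exponents tending to $\kappa_0$, gives the asymptotic formula and $\hat\mu\ge\kappa_0$. Also $\mu\ge\hat\mu$ unless $w\in\Gamma v$. The upper bound is the usual pigeonhole argument \cite{LN2,GGN2}. Almost every orbit $\Gamma v$ is dense. By Theorem \ref{th_G}, the points of a compact set that lie within $2^{-j\kappa}$ of some $\gamma v$ with $\|\gamma\|<2^{j+1}$ form a set of measure $O(2^{j(M-\kappa nl)})$. This is summable for $\kappa>\kappa_0$, so $\mu\le\kappa_0$ almost everywhere.
\end{proof}

\section{Counting theorem}\label{s_count}

Let $\cL_n$ be the space of unimodular lattices in $\R^n$, with its invariant probability measure $dL$. Let $\cL_n(R)$ be the set of those $L$ that contain $n$ independent vectors of length at most $R$. Write $\B$ for the closed unit ball and $\End(L)$ for the set of real matrices $X$ with $XL\subseteq L$. For an ellipsoid $E$ centered at $0$, put
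$$
\cN(L,E)=\#\{X\in\End(L):X\B\subseteq E,\ \det(1+X)=1\}.
$$

\begin{thm}\label{th_count}
Let $n\ge1$, $\eps>0$ and $R\ge2$. Suppose that the semi-axes $a_0\ge a_1\ge\dots\ge a_{n-1}$ of $E$ satisfy $a_0\le R$ and $a_1\le1/2$, and put $V=a_0a_1\cdots a_{n-1}$. Then
$$
\int_{\cL_n(R)}\cN(L,E)\,dL\ll_{n,\eps}R^\eps\Big(1+\frac{V^n}{a_0}\Big).
$$
\end{thm}

For $n=1$ we have $\cN=1$. From now on $n\ge2$ and, after a rotation, $E=\diag(a_0,\dots,a_{n-1})\B$. Put
$$
\Delta(\xi,X)=\det(\xi,X\xi,\dots,X^{n-1}\xi).
$$
The matrix $X$ is \emph{cyclic} if $\Delta(\cdot,X)$ is not identically zero, or equivalently if all its complex eigenspaces are one-dimensional.

\begin{lem}\label{l_dich}
Every $X$ counted by $\cN(L,E)$ is cyclic or singular.
\end{lem}

\begin{proof}
Suppose that an eigenvalue $\lambda$ has an eigenspace of dimension at least two. Since $X$ is similar to an integer matrix, $\lambda$ is an algebraic integer and its Galois conjugates have the same property. The second singular value of $X$ is at most $a_1$, so every two-dimensional complex subspace contains a unit vector $\xi$ with $\|X\xi\|\le1/2$. Thus all conjugates of $\lambda$ have modulus at most $1/2$, and $\lambda=0$.
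\end{proof}

\subsection{Cyclic matrices}

For a monic $f\in\Z[t]$ of degree $n$, let $\iota_f(m)$ be the number of ideals of index $m$ in $\Z[t]/(f)$. The following bound is proved in the Appendix. Its uniformity in $f$ is essential.

\begin{lem}\label{l_ideal}
$\sum_{m\le y}\iota_f(m)\ll_{n,\eps}y^{1+\eps}$.
\end{lem}

The characteristic polynomial $X\mapsto\chi_X$ is a submersion on the cyclic matrices. Let $\varrho_f$ be the smooth measures on its fibers for which $dX=d\varrho_f\,df$, where $df$ is Lebesgue measure on the coefficients.

\begin{lem}\label{l_fixed}
Let $\varphi\ge0$ be a Borel function supported on matrices of operator norm at most $R$. For every monic $f\in\Z[t]$ of degree $n$,
$$
\int_{\cL_n(R)}\sum_{\substack{X\in\End(L)\text{ cyclic}\\ \chi_X=f}}\varphi(X)\,dL\ll_{n,\eps}R^\eps\int\varphi\,d\varrho_f.
$$
\end{lem}

\begin{proof}
Let $L\in\cL_n(R)$, with independent vectors $\ell_1,\dots,\ell_n\in L$ of length at most $R$, and let $X$ be cyclic. There are $\gg R^n$ vectors $\xi\in L$ with $\|\xi\|\le nR$. For each of them, the polynomial $\Delta(\cdot,X)$, which has degree $n$, is nonzero at one of the points $\xi+\sum c_i\ell_i$ with integers $0\le c_i\le n$. So there are $\gg\rho^n$ vectors $\xi\in L$ with $\|\xi\|\le\rho:=(n^2+n)R$ and $\Delta(\xi,X)\ne0$. The left side is therefore
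\begin{equation}\label{eq_pairs}
\ll\rho^{-n}\int_{\cL_n}\sum_{(\xi,X)}\varphi(X)\,dL,
\end{equation}
where $\xi\in L$, $\|\xi\|\le\rho$, $X\in\End(L)$, $\chi_X=f$ and $\Delta(\xi,X)\ne0$.

Put $g=(\xi,X\xi,\dots,X^{n-1}\xi)$. Then $\xi=ge_1$ and $X=gC_fg^{-1}$, where $C_f$ is the companion matrix. The map $(\xi,X)\mapsto(g,f)$ is a diffeomorphism from $\{\Delta\ne0\}$ onto $\mathrm{GL}(n,\R)\times\R^n$, and in terms of Lebesgue measures
$$
d\xi\,dX=|\det g|^{1-n}\,dg\,df.
$$
Indeed, both sides are multiplied by $|\det h|$ under $g\mapsto hg$, and at $g=1$ the Jacobian matrix is triangular with diagonal entries $\pm1$. Write $m=\det g$ and $g=|m|^{1/n}hJ$, with $h\in G$ and $J=\diag(1,\dots,1,\operatorname{sgn}m)$. Then $d\xi\,d\varrho_f$ is a constant multiple of $dh\,dm$. Hence the function
$$
I(m)=\int_{\{h\in G:\ |m|^{1/n}\|he_1\|\le\rho\}}\varphi(hJC_fJh^{-1})\,dh
$$
satisfies $\int_\R I(m)\,dm\ll\rho^n\int\varphi\,d\varrho_f$. It is nonincreasing in $|m|$ on each half-line, and it vanishes for $|m|>R^{O(1)}$.

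For a pair in \eqref{eq_pairs}, $m$ is a nonzero integer, and $g^{-1}L$ is a $C_f$-stable lattice containing $\Z^n=\Z[t]/(f)$ with index $|m|$. The dual of $\Z[t]/(f)$ is a free module of rank one over this ring, so by duality there are $\iota_f(|m|)$ such lattices. Unfolding shows that the integral in \eqref{eq_pairs} is a constant multiple of $\sum_{m\ne0}\iota_f(|m|)I(m)$. By Lemma \ref{l_ideal} and monotonicity, this sum is $\ll R^\eps\int_\R I(m)\,dm$.
\end{proof}

We next sum over $f$. The condition $\det(1+X)=1$ says that $\chi_X(-1)=(-1)^n$.

\begin{lem}\label{l_sum}
Let $A>0$, and let $\varphi$ be the characteristic function of the set $\{X:X\B\subseteq E,\ |\Delta(e_1,X)|\ge R^{-A}\}$. Then
$$
\sum_{f}\int\varphi\,d\varrho_f\ll_{n,\eps,A}R^\eps\Big(1+\frac{V^n}{a_0}\Big),
$$
where $f$ runs over the monic integer polynomials of degree $n$ with $f(-1)=(-1)^n$.
\end{lem}

\begin{proof}
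Let $z$ be the first row of $X$ and $X'$ the matrix formed by the other rows. On the support of $\varphi$ we have $\|z\|\le a_0$, the $i$th row of $X'$ has length at most $a_i$, and $X'$ has operator norm at most $1/2$.

Apply the Gram--Schmidt process to $e_1,Xe_1,X^2e_1,\dots$ to get an orthonormal basis $v_1=e_1,v_2,\dots,v_n$. It depends only on $X'$. In this basis $X$ is upper Hessenberg, with subdiagonal entries $h_1,\dots,h_{n-1}\in(0,1/2]$. Denote its first row by $(z_1,\dots,z_n)$ and put $P_j=h_1\cdots h_j$, $P_0=1$. Let $q_j$ be the characteristic polynomial of the lower right block of size $n-j$. Expansion along the first row gives
$$
\chi_X=tq_1-\sum_{j=1}^nz_jP_{j-1}q_j.
$$
So, for fixed $X'$, the map $z\mapsto\chi_X$ is affine with Jacobian $P_1\cdots P_{n-1}=|\Delta(e_1,X)|$, and $d\varrho_f=dX'/(P_1\cdots P_{n-1})$.

We count the polynomials $f$ in the sum that arise from a fixed $X'$. Note that $|q_j(-1)|\asymp1$, and put $Q_j=q_j/q_j(-1)$. The difference of two such polynomials has the form $\sum u_jQ_j$ with $u_j\ll a_0P_{j-1}$ and $\sum u_j=0$. By partial summation it equals
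$$
\sum_{j=1}^{n-1}U_j(Q_j-Q_{j+1}),\qquad U_j=-(u_{j+1}+\dots+u_n)\ll a_0P_j.
$$
The polynomial $Q_j-Q_{j+1}$ has degree $n-j$ and leading coefficient of size $\asymp1$. Choosing the integer coefficients of the difference from the top down, we find $\ll\prod_{j=1}^{n-1}(1+a_0P_j)$ possibilities. Since $P_j$ decreases, the sum in the lemma is
\begin{equation}\label{eq_hess}
\ll\int\prod_{j=1}^{n-1}\Big(a_0+\frac1{P_j}\Big)dX'
\ll\sum_{k=0}^{n-1}a_0^{n-1-k}\int\prod_{i=1}^{n-1}h_i^{-k_i}\,dX',
\end{equation}
where $k_i=\min(k,n-i)$ and $X'$ ranges over the set described above, with $|\Delta(e_1,X)|\ge R^{-A}$. On this set $\prod h_i^{k_i}\ge|\Delta(e_1,X)|\ge R^{-A}$. At the cost of a factor $R^\eps$, we may therefore replace each exponent $k_i$ by $\vartheta k_i$, for some $\vartheta\in(0,1)$.

Put $V'=a_1\cdots a_{n-1}$ and $X'=\diag(a_1,\dots,a_{n-1})Y$. The rows of $Y$ lie in $\B$, so $dX'$ is at most $O(V'^n)$ times the standard Gaussian measure in $Y$. The vectors $Yv_1,\dots,Yv_{i-1}$ determine $v_1,\dots,v_i$, and conditionally on them $Yv_i$ is a standard Gaussian vector. The number $h_i$ is the length of the projection of $\diag(a_1,\dots,a_{n-1})Yv_i$ to the orthogonal complement of $v_2,\dots,v_i$ in $e_1^\perp$. This complement has codimension $i-1$. By interlacing of singular values,
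$$
h_i\ge\max_{1\le j\le n-i}a_{i+j-1}|\zeta_j|\ge\prod_{j=1}^{k_i}\big(a_{i+j-1}|\zeta_j|\big)^{1/k_i}\qquad(k\ge1),
$$
where the $\zeta_j$ are, conditionally, independent standard Gaussians. As $\vartheta<1$, the conditional expectation of $h_i^{-\vartheta k_i}$ is $\ll(a_i\cdots a_{i+k_i-1})^{-1}$. In the product of these bounds over $i$, each $a_j$ occurs at most $k$ times. Hence \eqref{eq_hess} is
$$
\ll R^\eps\sum_{k=0}^{n-1}a_0^{n-1-k}V'^{\,n-k}=R^\eps V'\sum_{k=0}^{n-1}V^{n-1-k}\ll R^\eps\Big(1+\frac{V^n}{a_0}\Big).\qedhere
$$
\end{proof}

\begin{pro}\label{p_cyc}
The bound of Theorem \ref{th_count} holds for the cyclic matrices counted by $\cN(L,E)$.
\end{pro}

\begin{proof}
By Lemmas \ref{l_fixed} and \ref{l_sum}, only the cyclic $X$ with $|\Delta(e_1,X)|<R^{-A}$ remain. A lattice $L\in\cL_n(R)$ has $R^{O(1)}$ endomorphisms of operator norm at most $R$. If one of them is cyclic, the form $\Delta(\cdot,X)$ takes a nonzero integer value at a vector of length $O(R)$, so its maximum on the unit sphere is $\gg R^{-n}$. The proportion of unit vectors $\xi$ with $|\Delta(\xi,X)|<R^{-A}$ is then $\ll R^{c(n-A)}$, for some $c=c(n)>0$. Averaging over rotations of $L$ shows that the remaining matrices contribute $O(1)$ if $A=A(n)$ is large.
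\end{proof}

\subsection{Singular matrices}

\begin{lem}\label{l_mean}
Let $0\le s\le d$, and let $\cC\subset(\R^d)^s$ be a symmetric convex body. The mean over $L\in\cL_d$ of the number of linearly independent $s$-tuples in $L^s\cap\cC$ is $\ll_d\vol(\cC)$.
\end{lem}

\begin{proof}
For $s<d$ the mean equals $\vol(\cC)$, by the Siegel--Rogers formula \cite{R}. Let $s=d$, and let $I(m)$ be the measure of the set of matrices $h$ with $\det h=\operatorname{sgn}m$ and $|m|^{1/d}h\in\cC$. It is nonincreasing in $|m|$ on each half-line, and $\vol(\cC)\asymp\int I(m)|m|^{d-1}dm$. By unfolding, the mean is a constant multiple of $\sum_{m\ne0}n_d(|m|)I(m)$, where $n_d(m)$ is the number of sublattices of index $m$ in $\Z^d$. It remains to use $\sum_{m\le y}n_d(m)\ll y^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_count}]
We use induction on $n$. By Lemma \ref{l_dich} and Proposition \ref{p_cyc}, it suffices to count the matrices $X$ of a given rank $d$, where $1\le d\le n-1$. Put $W=X\R^n$ and $\Lambda=L\cap W$.

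A pair consisting of $L\in\cL_n$ and a primitive sublattice $\Lambda$ of rank $d$ is described by the following data: the span $W$; the lattice $\Lambda\subset W$, of covolume $H$; the projection $\Lambda'$ of $L$ to $W^\perp$, of covolume $1/H$; and a point $y$ of the torus $\Hom(\Lambda',W)/\Hom(\Lambda',\Lambda)$. Here $L=\{\lambda'+y\lambda'+\lambda:\lambda'\in\Lambda',\lambda\in\Lambda\}$. Writing Haar measure in block triangular coordinates, one has the standard formula
\begin{equation}\label{eq_unf}
\int_{\cL_n}\sum_\Lambda(\cdots)\,dL=c_{n,d}\int(\cdots)\,H^n\,\frac{dH}{H}\,dW\,d\Lambda\,d\Lambda'\,dy,
\end{equation}
where the last four measures are the invariant probability measures. In our situation the nonzero vectors of $L$ have length $\gg R^{1-n}$, and $\Lambda$ contains $d$ independent vectors of length at most $R^2$. So we may restrict \eqref{eq_unf} to $R^{-O(1)}\le H\le R^{O(1)}$ and $H^{-1/d}\Lambda\in\cL_d(R^{O(1)})$.

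Let $E_W=E\cap W$. Denote by $a_W$ its largest semi-axis and by $V_W$ the product of its semi-axes. All its other semi-axes are at most $1/2$. The restriction $X_1=X|_W$ is counted by $\cN(\Lambda,E_W)$. The restriction $X_2=X|_{W^\perp}$ lies in the symmetric convex body
$$
\cC=\{X_2\in\Hom(W^\perp,W):X_2(\B\cap W^\perp)\subseteq E_W\},\qquad\vol(\cC)\ll V_W^{n-d}.
$$
Moreover, $X_2\in\Hom(\Lambda',\Lambda)-X_1y$, and $X_2$ induces a surjection $\bar X_2$ of $W^\perp$ onto $W/W_1$, where $W_1=X_1W$.

Fix $W$, $\Lambda$ and $X_1$, and put $\Lambda_1=\Lambda\cap W_1$. As $y$ varies, $X_1y$ is uniformly distributed in $\Hom(\Lambda',W_1)/\Hom(\Lambda',\Lambda_1)$. So for each $\bar X_2\in\Hom(\Lambda',\Lambda/\Lambda_1)$, the mean number of its admissible lifts $X_2$ is the volume of the fiber of $\cC$ over $\bar X_2$, divided by the covolume of $\Hom(\Lambda',\Lambda_1)$. This fiber is no larger than the central fiber $\cC_0$. A surjection $\bar X_2$ is a linearly independent tuple in the dual of $\Lambda'$. By Lemma \ref{l_mean}, the mean over $\Lambda'$ of the number of surjections in the projection $\bar\cC$ of $\cC$ is $\ll\vol(\bar\cC)$ divided by the covolume of $\Hom(\Lambda',\Lambda/\Lambda_1)$. Now $\vol(\cC_0)\vol(\bar\cC)\ll\vol(\cC)$, and the product of the two covolumes is the covolume $H^n$ of $\Hom(\Lambda',\Lambda)$. Thus the mean number of possible $X_2$ is $\ll V_W^{n-d}H^{-n}$.

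Insert this in \eqref{eq_unf}. The integral over $H$ gives $O(\log R)$, and the induction hypothesis applies to the integral over $\Lambda$. The matrices of rank $d$ therefore contribute
\begin{equation}\label{eq_grass}
\ll R^\eps\int\Big(V_W^{n-d}+\frac{V_W^n}{a_W}\Big)dW.
\end{equation}
The second term can be omitted when $d=1$, since then $\cN(\Lambda,E_W)=1$.

The ellipsoid $E$ lies within distance $1$ of the line $\R e_1$. Hence $V_W\le a_W\le\min(R,1/\operatorname{dist}(e_1,W))$. The set of $W$ with $\operatorname{dist}(e_1,W)\le t$ has measure $O(t^{n-d})$, so the integral of the first term in \eqref{eq_grass} is $O(\log R)$.

For the second term, substitute $W=aW'$ with $a=\diag(a_0,\dots,a_{n-1})$. Then $E_W=a(\B\cap W')$, and the Jacobian of this substitution on the Grassmannian is $V^d/V_W^n$. Also $a_W\ge a_0\|\mathrm{pr}_{W'}e_1\|$. For $d\ge2$ we get
$$
\int\frac{V_W^n}{a_W}\,dW\le\frac{V^d}{a_0}\int\frac{dW'}{\|\mathrm{pr}_{W'}e_1\|}\ll\frac{V^d}{a_0}\le1+\frac{V^n}{a_0},
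$$
because $V/a_0\le1$. This completes the induction.
\end{proof}

\section{Mixing theorem}\label{s_mix}

\subsection{Proof of Theorem \ref{th_mix} for $n\ge3$}

If $\Gamma_1$ is a normal subgroup of finite index in $\Gamma$, the kernel of a probability measure on $G$ for $\Gamma$ is an average of translates of its kernel for $\Gamma_1$. So we may assume that $\Gamma\subseteq\SL(n,\Z)$. Put
$$
\beta=Z^{-\sigma/(50n^2)},\qquad\beta'=\beta^{50},
$$
and let $F_0$ be the uniform probability density on $S_{\beta'}$. By \eqref{eq_volS}, $|S_{\beta'}|\gg1$.

To $x=\Gamma g$ attach the lattice $L={}^tg\Z^n$, and let $C=\{x:L\in\cL_n(Z)\}$. Outside $C$ the dual of $L$ has a nonzero vector of length $O(1/Z)$, so $|\X\setminus C|\ll1/Z$. If $s=g^{-1}\gamma g\in S'_{\beta'}$, then $X={}^t(s-1)$ is counted by $\cN(L,E)$, for an ellipsoid $E$ whose semi-axes are constant multiples of $\beta'Z$ and $\beta'\eta_i$. For this ellipsoid $V^n/a_0\asymp|S_{\beta'}|$. Lemma \ref{l_second} and Theorem \ref{th_count} give
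\begin{equation}\label{eq_L2}
\int_C\int_\X K_{F_0}(x,y)^2\,dy\,dx\ll Z^\eps\,\frac{1+|S_{\beta'}|}{|S_{\beta'}|}\ll Z^\eps.
\end{equation}

We remove the factor $Z^\eps$ by a short averaging. Let $G_0\cong\SL(2,\R)$ act on the last two coordinates if $l\le n-2$, and on the first two if $l=n-1$. Put $t=\beta^{-20}$ and $a_t=\diag(t,t^{-1})\in G_0$. Let $\nu$ be the law of $k_1a_tk_2$, where $k_1,k_2\in G_0$ are independent rotations through angles uniform in $[-\beta^2,\beta^2]$.

Since $n\ge3$, a unitary representation $\pi$ of $G$ without invariant vectors restricts to a tempered representation of $G_0$ (\cite[Ch.~V, \S3.3]{HT} and \cite{CHH}). So $\|\pi(\nu)\|$ is at most the norm of $\nu$ in the regular representation of $G_0$. The measure $\nu$ is at most $O(\beta^{-4})$ times the bi-$\mathrm{SO}(2)$-invariant probability measure on the double coset of $a_t$. The norm of the latter in the regular representation is the Harish-Chandra function at $a_t$, which is $O(t^{-1/2})$. Hence
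\begin{equation}\label{eq_gap}
\|\pi(\nu)\|\ll\beta^{-4}t^{-1/2}=\beta^6.
\end{equation}

Let $s$ and $g$ be independent, with laws $F_0$ and $\nu$. Define $F$ to be the density of
$$
s'=gsa_t^{-1}\quad\text{if }l\le n-2,\qquad s'=gsg^{-1}\quad\text{if }l=n-1.
$$
In the first case, $(s'-1)e_i=g(s-1)e_i\ll t\beta'\eta_i$ for $i\le n-2$, while $s'e_{n-1}=e_{n-1}+O(\beta^2)$ and $\eta_{n-1}=1$. In the second case all $\eta_i$ equal $r$, and $(s'-1)e_i\ll t^2\beta'r$ for $i<n$. In both cases $s'e_n\ll t^2\beta'Z$. Since $t^2\beta'=\beta^{10}$, the density $F$ is supported in $S_\beta$ for large $Z$.

Let $\pi$ be the action of $G$ on functions on $\X\times\X$, through the first variable in the first case and diagonally in the second. Then $D(F)=\|\pi(\nu)K_{F_0}-1\|_1$. The projection $\Pi$ onto the invariant functions is integration in $x$ in the first case. In the second it is integration in both variables, because the action of $G$ on $\X$ is mixing. In both cases $\Pi K_{F_0}=1$. Write $K_{F_0}=K'+K''$, where $K'(x,y)=1_C(x)K_{F_0}(x,y)$. By \eqref{eq_L2} and \eqref{eq_gap},
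$$
D(F)\le\|\pi(\nu)(K'-\Pi K')\|_2+2\|K''\|_1\ll\beta^6Z^\eps+Z^{-1}.
$$
For small $\eps$ this is $O(\beta)$.\qed

\subsection{Proof of Theorem \ref{th_mix} for $n=2$}

Here the averaging above is not available. Instead we bound the second moment with the exact constant. Put $\beta=Z^{-\sigma/6}$ and let $F$ be the uniform probability density on $S_\beta$. Then $|S_\beta|\gg Z^{\sigma/2}$. Let $R=Z^{\sigma/20}$ and $C=\{\Gamma g:\|g\|\le R\}$, so that $|\X\setminus C|\ll R^{-2}$. We shall prove that for some $c>0$,
\begin{equation}\label{eq_two}
\int_C\sum_{\gamma\in\Gamma}\Phi(x^{-1}\gamma x)\,dx\le1+O(Z^{-c}).
\end{equation}
By Lemma \ref{l_second}, this gives $\int_C\int_\X(K_F-1)^2\ll Z^{-c}+R^{-2}$. The theorem then follows from the Cauchy--Schwarz inequality, since $\X\setminus C$ contributes at most $2|\X\setminus C|$ to $D(F)$.

The identity contributes at most $\Phi(1)=|S_\beta|^{-1}$ to \eqref{eq_two}. Consider next the other $\gamma$ with $|\tr\gamma|\le2$. The number of them with $\|\gamma\|\le Y$ is $O(Y\log Y)$. Indeed, there are finitely many elliptic classes, and a conjugate $h\gamma_0h^{-1}$ of an elliptic element has norm $\asymp\|h\|^2$. A parabolic element has the form $\pm h\gamma_0^jh^{-1}$, with $\gamma_0$ one of finitely many unipotent matrices, and its norm is $\asymp1+|j|\,\|hp_0\|^2$, where $p_0$ is a fixed vector of $\gamma_0$. The orbit $\Gamma p_0$ stays away from $0$ and has $O(Y)$ points of norm at most $Y^{1/2}$.

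If $\|g\|\ll R$ and $g^{-1}\gamma g\in S'_\beta$, then $\|\gamma\|\ll R^2Z$ and $\|(\gamma-1)ge_1\|\ll R$. For a given $\gamma\ne1$, this confines $ge_1$ to a set of area $O(R^2/\|\gamma\|)$. The second column of $g$ contributes $O(R/\|ge_1\|)=O(R^2)$ to the Haar measure. By Lemma \ref{l_second}, these $\gamma$ contribute $O(R^4(\log Z)^2/|S_\beta|)$, which is admissible.

For hyperbolic $\gamma$ we extend the integral to all of $\X$. Each of the two components of the centralizer $G_\gamma$ is parametrized by the translation length $\ell$, and we give it the measure $d\ell$. Let $\psi$ be the density of the image of $\Phi(s)\,ds$ under the trace. Weyl's integration formula gives
$$
\psi(\tr\gamma)=2\sqrt{\tr^2\gamma-4}\int_{G_\gamma\backslash G}\Phi(x^{-1}\gamma x)\,dx.
$$
So the hyperbolic elements contribute at most
\begin{equation}\label{eq_hyp}
\sum_{[\gamma]}w_\gamma\,\psi(\tr\gamma),\qquad w_\gamma=\frac{\vol(\Gamma_\gamma\backslash G_\gamma)}{2\sqrt{\tr^2\gamma-4}},
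\end{equation}
where the sum is over the hyperbolic conjugacy classes of $\Gamma$. Let $\ell_0$ be the length of the primitive geodesic underlying $\gamma$. A hyperbolic class in the image of $\Gamma$ in $\mathrm{PSL}(2,\R)$ has two lifts with $\vol(\Gamma_\gamma\backslash G_\gamma)=\ell_0$ if $-1\in\Gamma$, and otherwise one lift with volume $2\ell_0$. The prime geodesic theorem \cite[Theorem 10.5]{I} states that the sum of $\ell_0$ over the classes of the image with $e^\ell\le x$ is $x+O(x^{1-c_0})$, for some $c_0>0$. Since $e^\ell=\tr^2\gamma+O(1)$, partial summation gives
\begin{equation}\label{eq_pgt}
\sum_{[\gamma]:\,|\tr\gamma|\le Y}w_\gamma=2Y+O(Y^{1-c_1})\qquad(Y\ge1)
\end{equation}
for some $c_1\in(0,1)$.

The function $\Phi$ is the density of $g'g^{-1}$, where $g=ku(y)$ and $g'=k'u(y')$ are independent with law $F$. We have
$$
k^{-1}k'=\begin{pmatrix}\alpha&0\\ \zeta&\alpha^{-1}\end{pmatrix},\qquad
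\tr(g'g^{-1})=\tau_0+\zeta(y'-y),
$$
where $\tau_0=\alpha+\alpha^{-1}=2+O(\beta^2)$. The variables $y,y'$ are uniform in $[-\beta Z,\beta Z]$ and independent of $k,k'$. With $Y=2|\zeta|\beta Z$, it follows that
$$
\psi(\tau)=\mathbb{E}\Big[\frac1Y\Big(1-\frac{|\tau-\tau_0|}{Y}\Big)_+\Big],\qquad
\mathbb{P}(Y\le x)\ll\frac{x}{\beta^2rZ}\ll xZ^{-\sigma/2}.
$$
Insert this in \eqref{eq_hyp} and fix $k,k'$. The hyperbolic traces of $\Gamma$ are bounded away from $\pm2$, so the sum vanishes if $Y$ is smaller than a certain positive constant. Otherwise we may replace $|\tau-\tau_0|$ by $|\tau|$ with a total error $O(1/Y)$, and \eqref{eq_pgt} shows that the sum is $1+O(Y^{-c_1})$. Thus \eqref{eq_hyp} is at most
$$
1+O\big(\mathbb{E}\min(1,Y^{-c_1})\big)=1+O(Z^{-c_1\sigma/2}).
$$
This proves \eqref{eq_two}.\qed

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{l_vol}]
Haar measure is a constant multiple of $\delta_0(\det g-1)$ times Lebesgue measure on matrices, where $\delta_0$ is the Dirac function. After a rotation we may assume that $v$ has the same span as $e^0$. Write $g=(g_1\,|\,Y)$, where $g_1$ has $l$ columns. Then $u=gv$ depends only on $g_1$, and $dg_1=\Vol(v)^{-n}du$. Rotate the span of $u$ to that of $e^0$. Then $\det g=\pm\Vol(u)\Vol(v)^{-1}\det Y_0$, where $Y_0$ is the lower square block of $Y$. By scaling in $Y$, the measure in question is a constant multiple of
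$$
\Vol(v)^{1-n}\int_\Omega T_u^M\,J\Big(\frac{\Vol(v)}{\Vol(u)\,T_u^{n-l}}\Big)\frac{du}{\Vol(u)},
$$
where $T_u^2=T^2-\|g_1\|^2=T^2+O(1)$ and $J(t)=\int_{\|Y\|<1}\delta_0(\det Y_0-t)\,dY$. Let $Y'$ and $Y_0'$ be $Y$ and $Y_0$ without the last column, with $\Vol(Y_0')=1$ if $l=n-1$. Integration over that column gives
$$
J(t)=c_n\int\Big(1-\|Y'\|^2-\frac{t^2}{\Vol(Y_0')^2}\Big)_+^{(n-1)/2}\frac{dY'}{\Vol(Y_0')}.
$$
Hence $J(0)>0$ and $|J(t)-J(0)|\ll|t|^{1/2}\int_{\|Y'\|<1}\Vol(Y_0')^{-3/2}dY'\ll|t|^{1/2}$. This proves the lemma with some positive constant in place of $c_\Gamma$. The proof of Theorem \ref{th_main} works with that constant, and comparison with Theorem \ref{th_G} for a fixed ball shows that it equals $c_\Gamma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_ideal}]
The function $\iota_f$ is multiplicative. Let $p$ be a prime and $k\ge1$, and let $\mathcal{I}$ be the set of ideals of index $p^k$ in $\Z[t]$ that contain some monic polynomial of degree $n$.

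We first bound $\#\mathcal{I}$, using the classical normal form for ideals of $\Z[t]$ (cf.\ \cite{Sz}). For $I\in\mathcal{I}$ and $0\le j\le n$, choose $F_j\in I$ of degree $j$ with least positive leading coefficient $c_j$. These polynomials generate $I$. We have $c_n=1$, the numbers $b_j=c_{j-1}/c_j$ are integers, and $p^k=c_0\cdots c_{n-1}=\prod_jb_j^j$. Moreover,
$$
b_jF_j=tF_{j-1}+\sum_{i<j}x_{ij}F_i
$$
with integers $x_{ij}$, and by adjusting $F_j$ we can arrange that $0\le x_{ij}<b_j$. The numbers $b_j$ and $x_{ij}$ determine $I$. Hence $\#\mathcal{I}\le(k+1)^np^k$.

The translations $t\mapsto t+c$ permute $\mathcal{I}$. The polynomials in a given $I\in\mathcal{I}$ have a common root $\alpha\in\overline{\mathbb{F}}_p$. If the translate of $I$ by $c$ contains $f$, then $\alpha-c$ is a root of $f$ modulo $p$. This happens for at most $n$ values $c\in\{0,\dots,p-1\}$. Counting the pairs $(I,c)$ in two ways, we obtain
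$$
\iota_f(p^k)\le\frac np\,\#\mathcal{I}\le n(k+1)^np^{k-1}.
$$
Therefore $\sum_m\iota_f(m)m^{-1-\eps}\le\prod_p\big(1+O_{n,\eps}(p^{-1-\eps})\big)\ll_{n,\eps}1$, and the lemma follows.
\end{proof}

\end{document}
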